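\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\re}{\preccurlyeq}
\newcommand{\ee}{\epsilon}
\newcommand{\ff}{\varphi}
\newcommand{\ov}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{On symplectic folding with handles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Schlenk proved that skinny ellipsoids and polydiscs fill every connected symplectic manifold of finite volume asymptotically. We show that in all dimensions at least eight the limit is reached at a finite aspect ratio, which depends only on the volume and the Gromov width. In particular, all these manifolds have packing stability. Nothing is assumed about compactness, rationality or the boundary. The statement is known to fail in dimension four, and it remains open in dimension six.
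\end{abstract}

\tableofcontents

\section{Introduction}

Volume is the only obstruction to mapping a ball into a connected manifold by a volume preserving embedding. Symplectic embeddings meet further obstructions, the first of which was found by Gromov \cite{Gr}. These obstructions weaken as the domain becomes long and thin.

To make this precise, let $D(a)\subset\CC$ be the open disc of area $a$, and put
\[
E(a_1,\dots,a_n)=\Big\{\sum_j \pi|z_j|^2/a_j<1\Big\},\qquad
P(a_1,\dots,a_n)=D(a_1)\times\dots\times D(a_n).
\]
Let $(M^{2n},\omega)$ be a connected symplectic manifold without boundary and of finite volume, and let $w(M)$ be its Gromov width. Denote by $p_a^E(M)$ the supremum of the fractions of $\Vol(M)$ that can be covered by a symplectically embedded multiple of $E(1,\dots,1,a)$. Define $p_a^P(M)$ in the same way with $P(1,\dots,1,a)$. Schlenk \cite[Theorem 3]{S1} used symplectic folding to prove that
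\[
\lim_{a\to\infty}p_a^E(M)=\lim_{a\to\infty}p_a^P(M)=1 .
\]
This leads to the question:

\medskip
\noindent{\it ``Are these limits attained?''}
\medskip

For ellipsoids the answer is yes if $M$ is closed and rational (Buse--Hind \cite{BH}), and if $M$ is the interior of a compact 4-manifold with smooth boundary (Edtmair \cite{E}). A positive answer implies \emph{packing stability}: every large enough number of equal balls can fill $M$ up to an arbitrarily small volume. This property was discovered by Biran \cite{B1}; see also \cite{BHO}, and \cite{O} for the complete solution of the ball packing problem for balls of dimension at least six. Whether every $M$ has packing stability is Problem 4 in \cite{CHLS} and Conjecture 13.2 in \cite{S2}. Cristofaro-Gardiner and Hind \cite{CH} disproved the conjecture in dimension four. They found bounded domains in $\RR^4$ which no ellipsoid and no polydisc can fill.

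Our main result is that there are no such examples from dimension eight on.

\medskip
\noindent{\bf Theorem 1}\;
{\it Let $(M^{2n},\omega)$ be a connected symplectic manifold of finite volume, $n\ge4$. There is a number $a_0$, depending only on $n$ and $\Vol(M)/w(M)^n$, such that
\[
p_a^E(M)=p_a^P(M)=1\qquad\text{for all }a\ge a_0 .
\]}

The shape of the cross-section plays no role. Write $p_j=\pi|z_j|^2$ for $(z_0,\dots,z_{n-1})\in\CC^n$ and $p=(p_1,\dots,p_{n-1})$. Let $\Delta\subset\RR_{\ge0}^{n-1}$ be compact, and let $f\colon\Delta\to[0,\infty)$ be continuous and positive at some interior point. Put
\[
X_f(\ee,L)=\{\,p/\ee\in\Delta,\ \ p_0\le L f(p/\ee)\,\}.
\]
The choice $f=1$ on the unit cube gives closed polydiscs, and $f=1-\sum p_j$ on the unit simplex gives closed ellipsoids.

\medskip
\noindent{\bf Theorem 2}\;
{\it Let $M$ be as in Theorem 1. There is $\ee_0>0$, depending only on $f$, $\Vol(M)$ and $w(M)$, such that for $\ee\le\ee_0$ the set $X_f(\ee,L)$ embeds symplectically in $M$ whenever its volume is less than $\Vol(M)$.}

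\medskip
\noindent{\bf Corollary 3}\;
{\it Let $M$ be as in Theorem 1.
\begin{itemize}
\item[(i)] If $a_n/a_1$ is large enough, then every ellipsoid $E(a_1,\dots,a_n)$ of volume less than $\Vol(M)$ embeds in $M$.
\item[(ii)] For all large $N$, the manifold $M$ can be filled up to an arbitrarily small volume by $N$ disjoint equal multiples of $X_f(1,1)$. In particular, $M$ has packing stability with respect to balls and to polydiscs.
\end{itemize}}

One dimension is left between Theorem 1 and the examples of \cite{CH}, and we are not able to settle it.

\medskip
\noindent{\bf Question}\; {\it Does Theorem 1 hold for $n=3$?}
\medskip

\noindent
We show in subsection \ref{s:six} that the gain on which our proof rests disappears in this dimension.

The difficulty in Theorem 2 is that $M$ may have arbitrarily narrow necks, while the cross-section of the domain stays fixed. We prove that a long domain can be traded for one of arbitrarily small cross-section, at the price of a little room in one Darboux chart (Theorem \ref{t:thin}). To this end we view the domain as the region below the graph of a Hamiltonian on $\CC^{n-1}$. Two Hamiltonians with the same integral differ by commutators, and a commutator can be absorbed by a handle attached to the base plane. The problem is to find enough handles. Proposition \ref{p:handles} creates handles, with no loss of volume, by changing the Hamiltonian in one complex direction. By Lemma \ref{l:lantern}, a handle can undo about half of such a change, and it can do so in all factors of a polydisc at once. Three factors therefore leave a surplus.

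Several ingredients come from earlier work. The description by subgraphs, Lemma \ref{l:deform}(i) and the use of Banyaga's theorem are taken from Edtmair \cite{E}. Guth \cite{Gu} used a punctured torus to construct embeddings, and inserting a commutator by means of a handle is the mechanism of \cite{O}. The surface in Proposition \ref{p:handles} is modelled on Biran's decomposition \cite{B2} along a hyperelliptic curve. The factor one half comes from the extremal case of the Milnor--Wood inequality \cite{W}. Lemmas \ref{l:fold} and \ref{l:fill} are relative versions of the folding arguments in \cite{S1}.

\section{Subgraphs}

All embeddings are symplectic, and embeddings of compact sets are defined on neighbourhoods. Put $k=n-1$. We work in $\RR^2\times\CC^k$ with coordinates $(s,t,z)$ and the form $ds\wedge dt+\omega_0$. For $a\in(0,\infty)^k$ write $|a|=\max a_j$ and $[a]=a_1\cdots a_k$. A number $r$ also stands for the vector $(r,\dots,r)$.

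A \emph{Hamiltonian} $H$ is a smooth function with compact support in $(0,1)\times\CC^k$. Its flow $\ff_H^t$ is defined by $\iota_X\omega_0=dH_t$, and $\ff_H=\ff_H^1$. Put $\|H\|=\sup|H|$. For $\ff\in\Ham(K)$ let $\|\ff\|$ be the infimum of $\|H\|$ over the Hamiltonians supported in $K$ that generate $\ff$. This quantity is subadditive and invariant under inversion and conjugation. The product of the flows of $H$ and $H'$ is generated by $H\#H'=H_t+H'_t\circ(\ff_H^t)^{-1}$.

A \emph{time profile} is a non-negative function in $C_c^\infty(0,1)$ of integral $1$. Fix a time profile $\beta\le2$ with $\beta(t)=\beta(1-t)$. We identify a function $G$ on $\CC^k$ with the Hamiltonian $\beta(t)G(z)$. We call $G$ \emph{toric} if it is a smooth compactly supported function of $p$, and then $\int G=\int G\,dp$. Fix a toric function $0\le\chi\le1$ which is supported in $P(2)$ and equals $1$ on $\ov{P(1)}$, and put $\chi_a(p)=\chi(p_1/a_1,\dots,p_k/a_k)$.

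We often use the following \emph{Loop Lemma} \cite[Lemma 3.2 and its proof]{S1}. Suppose that two bounded simply connected plane domains of equal area are each foliated, away from one point, by nested loops which are round near that point. Then there is an area preserving diffeomorphism between them which takes loops to loops. The image of one transversal from the centre to the boundary can be prescribed.

\medskip
\noindent{\bf Definition}\;
The \emph{subgraph} of $H$ is $W(H)=\{s<H_t(z)\}$. We write \emph{$H'\re H$ with depth $R$ over $K$} if there are compact sets $I\subset(0,1)$ and $K'\subset K$ such that
\begin{itemize}
\item[(i)] $H$ and $H'$ are supported in $I\times K'$ and are larger than $-R$;
\item[(ii)] there is an embedding $W(H')\hookrightarrow W(H)$ which is the identity outside $[-R,\infty)\times I\times K'$.
\end{itemize}
Depth $0$ means that every $R>0$ will do.
\medskip

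The relation is transitive, and it holds if $H'\le H$. An embedding as in (ii) maps points of $[-R,\infty)\times I\times K'$ into this set, because it is injective.

\begin{lemma}\label{l:deform}
Let $K$ be an open polydisc. All Hamiltonians are supported in $(0,1)\times K$.
\begin{itemize}
\item[(i)] Let $H^\lambda>-R$, $0\le\lambda\le1$, be a smooth family with constant time-one map. Then $H^0\re H^1$ with depth $R$ over $K$.
\item[(ii)] If $\|\ff_H^{-1}\ff_{H'}\|<\eta$, then $H'\re H+\eta\xi$ with depth $3(\|H\|+\|H'\|+\eta)$ over $K$, for a cut-off function $0\le\xi\le1$ on $(0,1)\times K$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Parametrize the graph of $H^\lambda$ by $(t,z)\mapsto(H^\lambda_t(\ff^t_{H^\lambda}z),t,\ff^t_{H^\lambda}z)$. The pull-back of the symplectic form is $\omega_0$ for every $\lambda$. Contracting the symplectic form with the $\lambda$-derivative of the parametrization therefore gives a closed 1-form on the graph. It vanishes for $t$ near $0$ and $1$ and for $z$ outside the supports, so it has a primitive which vanishes there too. Extend the primitive independently of $s$, and cut it off for large $s$ and above $s=-R$. Along the graph, its Hamiltonian vector field differs from the $\lambda$-derivative by a characteristic vector. Its flow thus carries $W(H^0)$ to $W(H^1)$.

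(ii) Choose $E$ with $\|E\|<\eta$ such that $H''=H\#E$ generates $\ff_{H'}$. Then $H'=H''\#L$, where $L$ generates a loop and $\|L\|\le\|H''\|+\|H'\|$. The functions $L^\lambda_t(z)=\lambda L_t(z/\sqrt\lambda)$, $0<\lambda\le1$, also generate loops in $K$. Apply (i) to the family $H''\#L^\lambda$, and note that $H''\#L^\lambda\le H+\eta\xi$ for small $\lambda$.
\end{proof}

\noindent{\bf Remark.}
The lemma also holds on the closed polydisc $\ov{P(a)}$ for \emph{split} Hamiltonians $\sum_j H^j_t(z_j)$, where $H^j$ has compact support in $D(a_j)$. One carries out the proof in each factor and adds the primitives. Near the face $p_j=a_j$ the sum does not depend on $z_j$, so its flow preserves $\RR^2\times\ov{P(a)}$. In (ii) the error is then $k\eta\,\xi(t)$, with $\xi$ a function of $t$ alone. \hfill$\Diamond$

\medskip
We record three rules. The constant $C$ is absolute.
\begin{itemize}
\item[(R1)] Let $H,H'>-R$ be linear combinations, with time dependent coefficients, of the same Poisson commuting functions. If $\int H_t\,dt=\int H'_t\,dt$, then $H'\re H$ with depth $R$.
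\item[(R2)] Let $G_0,G,G'$ be toric, and let $G'\re G$ with depth $R$. Then $G_0+G'\re G_0+G$ with depth $C(R+\|\min(G_0,0)\|)$.
\item[(R3)] If $G'\re G$ with depth $R$ over $P(r)$, then $\sigma G'(p/\sigma)\re\sigma G(p/\sigma)$ with depth $\sigma R$ over $P(\sigma r)$.
\end{itemize}
Rule (R1) is Lemma \ref{l:deform}(i) for the linear homotopy. For (R2), use (R1) to put the two summands in different halves of the time interval, and compress the given embedding into one half by $(s,t)\mapsto(2s,t/2)$. The result holds over the union of the original set and the support of $G_0$. Rule (R3) follows by conjugating with $(s,t,z)\mapsto(\sigma s,t,\sqrt\sigma z)$.

\section{Flexibility}

\subsection{Folding a spike}

A \emph{spike} is a set $S\times\ov{P(a)}$, where $S\subset\{s\ge0\}$ is a compact disc which meets $\{s=0\}$ in an interval $J$. We call $J$ the \emph{port} and $P(a)$ the \emph{cross-section}. Let $Q(b)\subset\CC^k$ be the product of the centred squares of areas $b_j$.

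\begin{lemma}\label{l:fold}
For $0<\eta<1$ there is $C=C(\eta,k)$ with the following property. Let $b_j\ge Ca_j$ for all $j$, and let $U\subset\{s\ge0\}$ be a rectangle whose lower edge contains $J$ in its interior. If
\[
\area(S)\,[a]\le(1-\eta)\Big(\area(U)-C\max_j\sqrt{a_jb_j}\Big)[b],
\]
then the spike embeds in $U\times Q(b)$ by a map which is the inclusion near the port.
\end{lemma}

\begin{proof}
Place in $Q(b)$ a rectangular grid of cells $Q_1,\dots,Q_m$, each a product of squares of areas slightly larger than $a_j$, with $m[a]\ge(1-\eta)[b]$. Number them so that consecutive cells are adjacent. Put $d=\max\sqrt{a_jb_j}$. A Hamiltonian isotopy moves $\ov{P(a)}$ within $Q(b)$ into the interior of $Q_1$: first deform the discs, then translate. Further translations move it from $Q_l$ to $Q_{l+1}$. Suitably normalized, each of the Hamiltonians $K$ involved is $O(d)$ on the moving set.

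Choose in $U$ a disc $U_0$ and three disjoint bands of area $O(d)$, with $\area(U_0)\ge\area(U)-Cd$. The first band joins a collar of $J$ to $U_0$. The other two have both ends on $U_0$. Form an abstract disc $\widetilde S$ from the collar and $m$ copies of $U_0$. Join the collar to the first copy by a thin strip in the first band, and join copy $l$ to copy $l+1$ by a thin strip in the second or third band, according to the parity of $l$.

Map $\widetilde S\times\ov{P(a)}$ to $U\times Q(b)$ as follows. Over copy $l$ of $U_0$ use the product map with fibre in $Q_l$. Over a strip, in area preserving coordinates on its band, use the lift
\[
(s,t,z)\mapsto\big(s+K_t(\ff_K^tz),\,t,\,\ff_K^tz\big).
\]
The map is symplectic. It is injective because different pieces over the same part of $U$ have disjoint fibres. Finally, $\area(\widetilde S)>\area(S)$, so $S$ embeds in $\widetilde S$ relative to the port.
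\end{proof}

The subgraph of $L\chi_a$ is contained in the union of $\{s<0\}$ and a spike with cross-section $P(2a)$ and base area $2L$. Since $Q(b/2)\subset P(b)$, the lemma and (R1) give

\begin{corollary}\label{c:fold}
There is $C=C(k)$ such that, if $b_j\ge Ca_j$ for all $j$ and $L>0$, then
\[
L\chi_a\re C\Big(L[a]/[b]+\max_j\sqrt{a_jb_j}\Big)\chi_b
\]
with depth $0$ over $P(2b)$.
\end{corollary}

\subsection{Creating handles}

For $y>0$ define functions of one variable $x\ge0$ by
\[
\ell_y=(y-x)_+,\qquad q_y=\frac{(y-x)_+^2}{2y},\qquad
u_y=\ell_{2y}-4\ell_y,\qquad h_y=\ell_y-3q_y .
\]
Both $u_y$ and $h_y$ have integral zero. For $a\in(0,\infty)^k$ put
\[
u_i^a(p)=u_{a_i}(p_i)\prod_{j\ne i}\one_{[0,a_j]}(p_j),\qquad
h_i^a(p)=h_{a_i}(p_i)\prod_{j\ne i}\one_{[0,a_j]}(p_j).
\]

\noindent{\bf Definition}\;
Let $R\ge\max(|a|,\eta)$. A smooth function $\Phi(p)$ on $\ov{P(a)}$ with $\|\Phi\|\le R$ is \emph{$(g,R,\eta)$-admissible} if one of the following holds.
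\begin{itemize}
\item[(i)] $\Phi$ has compact support in $P(a)$, and $\|\psi^{-1}\ff_\Phi\|<\eta$ for a product $\psi$ of $g$ commutators of elements of $\Ham(P(a))$ of norm less than $R$.
\item[(ii)] $\Phi=\sum_j\Phi_j(p_j)$, and each $\Phi_j$ satisfies (i) on the disc $D(a_j)$.
\end{itemize}

The next proposition says that $g$ commutators can be bought for $(g+1)u_i^a$.

\begin{proposition}\label{p:handles}
For every $g\ge1$ there is $C=C(g,k)$ with the following property. Let $\Phi$ be $(g,R,\eta)$-admissible on $\ov{P(a)}$, let $1\le i\le k$, and let $\mathcal N$ be any neighbourhood of $\bigcup_j\{p_j=a_j\}$. Then there are toric functions $G_-\re G_+$, with depth $CR$ over $P(3a)$, such that $\|G_\pm\|\le CR$ and
\begin{equation}\label{e:cost}
G_+-G_-\le(g+1)\,u_i^a-\Phi\,\one_{P(a)}+C\,(\eta+R\,\one_{\mathcal N})\,\one_{P(3a)} .
\end{equation}
\end{proposition}

\begin{proof}
We may take $i=1$. Write $F=\ov{P(a)}=\ov{D(a_1)}\times F'$, and put $m=2g+2$ and $I=[\frac14,\frac34]$. Choose $a_1<b'<b$ with $b-a_1$ small.

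\step1 {\it The target.}
Choose toric functions $\Lambda\ge0$ and $0\le\chi'\le1$ supported in $P(3a)$ such that
\begin{itemize}
\item $\chi'=1$ and $\Lambda\ge2b-p_1$ near $\ov{D(2b)}\times F'$;
\item $\Lambda=2b-p_1$ near $\ov{D(2b')}\times F'$;
\item $\Lambda\le\ell_{2a_1}(p_1)\one_{F'}+\eta$ outside $\mathcal N$.
\end{itemize}
Let $\beta_1,\dots,\beta_m$ be time profiles supported in disjoint intervals $I_\nu$ inside $I$, and let $\beta_0$ be a time profile with $\beta_0\ge1$ on $I$. Put
\[
T=\eta\beta_0\chi'+\tfrac12\sum_{\nu=1}^m\beta_\nu\Lambda .
\]
On a set $O=D(2b')\times O'$, with $O'$ a polydisc around $F'$, the flow of $T$ makes $g+1$ full turns. Hence $\ff_T$ is the identity on $O$.

Let $\psi$ be an area preserving embedding of $\ov{D(a_1)}$ into the open upper half of $D(2b')$, and choose $\Psi\in\Ham(O)$ which equals $\psi\times\mathrm{id}$ on $F$. As $\Psi$ commutes with $\ff_T$, the Hamiltonians $T\circ\Psi$ and $T$ have the same time-one map. By Lemma \ref{l:deform}(ii) and (R1), we have $T\circ\Psi\re G_+$ with depth $CR$, for a toric function $G_+$ with
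\begin{equation}\label{e:plus}
G_+\le(g+1)\,\ell_{2a_1}(p_1)\one_{F'}+C\eta\quad\text{outside }\mathcal N .
\end{equation}
In Steps 2 and 3 we suppress the factor $F'$, on which all maps are the identity.

\step2 {\it A band inside an ellipsoid.}
For small $\delta>0$ let $\mathcal B\subset\RR^2\times\ov{D(a_1)}$ be the union of the hypersurface $\{s=0\}$ and the \emph{thick part}
\[
\big\{(s,t,w)\ \big|\ 0\le t\le1,\ |s|\le\delta+\beta(t)(a_1-\pi|w|^2)\big\}.
\]
The thick part is a band with one lump on each side, and each lump is the subgraph of $\ell_{a_1}$.

By the Loop Lemma, applied symmetrically, there is an area preserving embedding $j$ which takes the line $\{s=0\}$ to the real axis and takes $\{0\le t\le1,\ |s|\le\delta+c\beta(t)\}$ into $D(2c+b'-a_1)$ for $0\le c\le a_1$. Map $\mathcal B$ to $\CC^2$ by $(z_0,z_1)=(w,j(s,t))$, and put $\mu=2p_0+p_1$. The thick part lands in $\{\mu<2b'\}$. The part of the image in $\{\mu\ge2b'\}$ consists of two ends, namely
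\[
\Pi_1(c,w)=\big(w,\sqrt{c/\pi-2|w|^2}\,\big),\qquad c\ge2b',
\]
and its image under $\sigma(z_0,z_1)=(z_0,-z_1)$. Note that $\sigma$ is the half period map of the circle action generated by $\mu$. We want to turn the first end into
\[
\Pi_0(c,w)=\Big(\sqrt{c/(2\pi)-|\psi(w)|^2/2}\,,\ \psi(w)\Big).
\]

The reduced space of $\{\mu=c,\ z_1\ne0\}$ is an open disc of area $c/2>a_1$. Both $\Pi_0(c,\cdot)$ and $\Pi_1(c,\cdot)$ project to area preserving embeddings of $\ov{D(a_1)}$ into this disc. For $\Pi_0$ this holds because the images of $\psi$ and $-\psi$ are disjoint. The two embeddings are related by a compactly supported Hamiltonian isotopy, which can be chosen smoothly in $c\in[2b',4b]$. Its Hamiltonians define a circle invariant function on $\CC^2$, which we cut off in $\mu$. The flow of this function takes $\Pi_1(c,w)$ to $\Pi_0(c,w)$, up to a rotation by an angle $\vartheta(c,w)$. Both maps pull the symplectic form back to the area form in $w$, so $d\vartheta\wedge dc=0$. Thus $\vartheta$ depends only on $c$, and we remove it by the flow of a function of $\mu$.

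We have found a symplectomorphism of $\CC^2$ which preserves $\mu$, commutes with $\sigma$, and takes $\Pi_1$ to $\Pi_0$ for $2b'\le c\le4b$. Apply it, and cut the two ends at $p_0=b$. Then $\mathcal B$, so truncated, lies in
\begin{equation}\label{e:band}
\{\mu<2b'\}\ \cup\ \big[0,\sqrt{b/\pi}\,\big]\times\big(\pm\psi(\ov{D(a_1)})\big),
\end{equation}
and the fibres of its two ends are parametrized by $\psi$ and $-\psi$.

\step3 {\it A surface of genus $g$.}
For $1\le\nu\le m$ the Loop Lemma gives an area preserving embedding $j_\nu\colon\ov{D(b)}\to\{s>\eta/4,\ t\in I_\nu\}$ with
\[
j_\nu(\ov{D(c)})\subset\{s<\eta/2+c\beta_\nu(t)\},\qquad0\le c\le b,
\]
which takes the positive real radius to a segment pointing down inside $\{s<\eta/2\}$. The map $j_\nu\times\mathrm{id}$ embeds the set \eqref{e:band} in $W(T)$. Prolong the end with fibre $\psi$ vertically down to $s=0$. For $\nu<m$ prolong the end with fibre $-\psi$ down to $s=\eta/8$, and join these $m-1$ ends by a horizontal segment at this height, again with fibre $-\psi$. All these pieces are disjoint except where they are joined.

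Now apply $\mathrm{id}\times\Psi^{-1}$, which takes $W(T)$ to $W(T\circ\Psi)$. The ends arriving at $s=0$ acquire the fibre $F$, embedded by the identity. Attach them to the box $[-A,0]\times I\times F$, where $A$ is a large multiple of $R$.

The hypersurfaces that join the box, the thick parts and the horizontal segment have the form $(\text{interval})\times F$, and the symplectic form restricts on them to $\omega_0$. Near their ends we already have symplectic product charts. By the relative coisotropic neighbourhood theorem (Moser's argument, see \cite{MS}) these charts extend along the hypersurfaces. We obtain an embedding into $W(T\circ\Psi)$ of
\[
Y=\Sigma\times F\ \cup\ \{2m\text{ lumps}\}.
\]
Here $\Sigma$ is the rectangle $[-A,0]\times I$ with a thin ribbon graph attached, and each lump is a subgraph of $a_1-p_1$ over an interval of $\partial\Sigma$. The embedding is the inclusion on the box, and it takes the rest of $Y$ into $\{s>0\}$.

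The $m$-th band is attached at one end only and does not affect the topology. Apart from it, $\Sigma$ has two vertices, the rectangle and the horizontal segment, and $2g+1$ edges. All edges reach both vertices from above, so they have the same cyclic order at both. Following the boundary twice along an edge shifts the index of the edge by $2$. As $2g+1$ is odd, $\partial\Sigma$ is connected. Since $\Sigma$ has Euler characteristic $1-2g$, its genus is $g$.

\step4 {\it Inserting the commutators.}
Choose $2m+4g$ disjoint intervals inside $I$. On each of the first $2m$ put the Hamiltonian $a_1-p_1$, multiplied by a time profile. On the remaining ones, which have equal lengths, put Hamiltonians that generate the $4g$ letters of the product of commutators given by admissibility. If a letter is generated by $K_t$, generate its inverse by $-K_{c-t}$ on the partner interval. In the split case we take the sum over the factors, so that the same $4g$ intervals serve all of them. Call the resulting function $V$. Then $\|V\|\le CR$.

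In the rectangle $[-A,0]\times I$ glue each interval of the upper edge that carries a letter to its partner, by $(s,t)\mapsto(-s,c-t)$. This gives a surface $\Sigma'$ of genus $g$ with connected boundary. For $A>\|V\|$, the part of $\{s<V\}$ that protrudes over one of these intervals fits exactly into the gap under its partner. Hence
\[
\{-A\le s<V\}\subset\RR\times I\times F
\]
is a subset of $\Sigma'\times F$ with $2m$ lumps attached. Since $\area(\Sigma')<\area(\Sigma)$, the classification of surfaces and Moser's theorem give an area preserving embedding of $\Sigma'$ into $\Sigma$ which is the identity along the lower edge and matches the intervals that carry lumps. So $\{-A\le s<V\}$ embeds in $Y$, by a map which is the identity near $s=-A$.

Apply Lemma \ref{l:deform}(ii), or its split version, on the time interval that carries the commutators. After a shear $s\mapsto s-C\eta\xi(t)$ it shows that we may replace $V$ by a function $V'_t(p)$, compactly supported in time inside $I$, with
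\[
\|V'\|\le CR,\qquad\int V'_t\,dt\ge2m(a_1-p_1)+\Phi-C\eta .
\]
The depth needed is at most $CR$, and we take $A$ larger than this depth and than $\|V'\|$.

\step5 {\it The domain.}
Choose cut-off functions $\gamma_\pm(t)$ and toric cut-off functions $\chi_\pm$ as follows. We require $\gamma_+=1$ on $I$ and $\chi_+=1$ on $F$, while $\gamma_-$ and $\chi_-$ have compact support in the interiors of $I$ and $F$. Moreover, $\gamma_-=1$ on the time support of $V'$, $\int(\gamma_+-\gamma_-)\le\eta/A$, and $\chi_\pm=\one_F$ outside $\mathcal N$. Put
\[
H=-A\gamma_+\chi_++\chi_-\,(A\gamma_-+V').
\]
The subgraph $W(H)$ is the union of $W(-A\gamma_+\chi_+)$ and a subset of $\{-A\le s<V'\}$. Map the first part by the identity and the second by Step 4. The first part is disjoint from the image of $Y$, so this shows $H\re T\circ\Psi$. By (R1), the toric function $G_-=\int H_t\,dt$ satisfies $G_-\re H\re T\circ\Psi\re G_+$ with depth $CR$. Outside $\mathcal N$,
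\[
G_-\ge\big(4(g+1)\,\ell_{a_1}(p_1)+\Phi-C\eta\big)\one_F .
\]
Together with \eqref{e:plus} this is \eqref{e:cost}.
\end{proof}

\subsection{A relation in the disc}

The following is a version of the lantern relation in which the three twists are linear shears almost everywhere.

\begin{lemma}\label{l:lantern}
For every small $\eta>0$ there are compactly supported radial functions $\tilde q,\tilde\ell$ on $D(1)$ and a map $\gamma\in\Ham(D(1))$ with the following properties. We have $|\tilde q-q_1|\le C\eta$, $|\tilde\ell-\ell_1|\le C\eta$ and $\|\gamma\|\le C$. The map $\zeta=\ff_{\tilde\ell}$ commutes with $\alpha=\ff_{\tilde q}$ and with $\gamma$, and
\[
\big\|\zeta^{-1}\cdot\alpha\cdot(\gamma\alpha\gamma^{-1})\cdot(\gamma^2\alpha\gamma^{-2})\big\|\le C\eta .
\]
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Give the torus $\RR^2/\ZZ^2$ the form $2\,dx\wedge dy$. Its quotient by $-1$ is a sphere of area $1$ with four cone points. The matrices
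\[
\tau=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
\gamma=\begin{pmatrix}0&-1\\1&-1\end{pmatrix}
\]
satisfy $\gamma^3=1$ and $\tau\cdot(\gamma\tau\gamma^{-1})\cdot(\gamma^2\tau\gamma^{-2})=-1$. Let $w$ be a local coordinate at each cone point for a $\gamma$-invariant Euclidean structure. Remove the image of $0$, and smooth the other three cone points by the area preserving coordinate $w^2/(\sqrt2|w|)$. The result is an open disc $\mathbb D$ of area $1$ on which $\gamma$ acts.

Choose an odd function $\varrho$ with $\varrho(y+1)=\varrho(y)+2$ and $|\varrho(y)-2y|\le4\eta$, such that $\varrho=0$ for $|y|\le\eta$ and $\varrho=1$ for $|y-\frac12|\le\eta$. Put $\alpha(x,y)=(x+\varrho(y),y)$ and $\alpha_i=\gamma^{i-1}\alpha\gamma^{1-i}$. These maps are the identity near the four points, so they descend to $\Ham(\mathbb D)$.

On the torus, $\alpha=\tau\ff_e$ for an even periodic function $e(y)$ with $\|e\|=O(\eta)$, which equals a constant minus $2(y-y_0)^2$ near $y_0=0,\frac12$. Hence $\alpha_1\alpha_2\alpha_3=-\ff_E$, where $E$ is even and $\|E\|=O(\eta)$. Near each of the four points, $E_t$ is a constant plus a quadratic form which does not depend on $\eta$.

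Cut these quadratic forms off in balls of radius $r\ll\eta$. The new function $E'$ descends to $\mathbb D$, and we normalize it to vanish near the puncture. Then $\|E'\|=O(\eta)$. On $\mathbb D$ the map $\ff_{E'}$ differs from $\alpha_1\alpha_2\alpha_3$ by four maps, supported in small annuli around the four points. Each is a fixed map, independent of $\eta$, rescaled by the factor $r$.

Three of these maps are compactly supported in small discs of $\mathbb D$. By the theorems of Smale \cite{Sm} and Moser they are Hamiltonian, and by scaling their norms are $O(r^2)$. For the same reasons, the fourth is a power of a Dehn twist $\zeta$ in its annulus times a map of norm $O(r^2)$. We choose $\zeta$ to preserve the circles $|w|=\mathrm{const}$. Thus
\begin{equation}\label{e:power}
\|\zeta^{-l}\alpha_1\alpha_2\alpha_3\|=O(\eta)\quad\text{for some }l\in\ZZ .
\end{equation}

Near the puncture $\gamma$ is a rotation. Cut this rotation off at a scale between $r$ and $\eta$. Then $\gamma\in\Ham(\mathbb D)$, it commutes with $\zeta$, and the maps $\alpha_i$ are unchanged. Cut-offs at different scales differ by the flow of a bounded function of $|w|$, so $\|\gamma\|\le C$.

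By the Loop Lemma we may identify a closed subdisc of $\mathbb D$ containing all supports with a round disc in $D(1)$, so that the circles around the puncture and the curves $y=\mathrm{const}$, $\eta/2\le y\le\frac12-\eta/2$, become round. The curve at height $y$ encloses the area $p=1-2y$, and $\alpha$ rotates it by $\varrho(y)=1-p+O(\eta)$. Therefore $\alpha=\ff_{\tilde q}$ with $\tilde q=q_1+O(\eta)$. With the appropriate direction of the twist, $\zeta=\ff_{\tilde\ell}$ with $\tilde\ell=\ell_1+O(\eta)$. Finally, apply the Calabi homomorphism to \eqref{e:power}. Since $\int q_1=\frac16$ and $\int\ell_1=\frac12$, we get $l=1$.
\end{proof}

\begin{corollary}\label{c:machine}
Let $k\ge3$ and $g\ge2$. There is $C=C(g)$ such that for every $a$ and every small $\eta>0$ there is a $(g,C|a|,\eta)$-admissible function $\Phi$ on $\ov{P(a)}$ with
\[
\big|\Phi-(2g-3)(h_1^a+h_2^a+h_3^a)\big|\le\eta .
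\]
\end{corollary}

\begin{proof}
Put $N=2g-3$. Let $x,y$ generate the fundamental group of a pair of pants, and consider the $N$-fold cyclic cover given by $x,y\mapsto1\in\ZZ/N$. As $N$ is odd, the cover has three boundary circles, and so its genus is $(N-1)/2=g-2$. In the free group on $x,y$, a product of conjugates of $x^N$, $y^N$ and $(xy)^{-N}$ is therefore a product of $g-2$ commutators.

Substitute $x=\alpha_1$ and $y=\alpha_2$. By Lemma \ref{l:lantern}, $(xy)^{-1}$ is $O(\eta)$-close to $\alpha_3\zeta^{-1}$. Two more commutators turn the product of conjugates of $\alpha_1^N,\alpha_2^N,\alpha_3^N$ into a conjugate of $\alpha^{3N}$. Hence $\alpha^{3N}\zeta^{-N}$ and its inverse are $O(\eta)$-close to products of $g$ commutators. The entries are words of bounded length in $\alpha$ and $\gamma$, so their norms are bounded independently of $\eta$. Now take
\[
\Phi=N\sum_{j=1}^3a_j\,(\tilde\ell-3\tilde q)(p_j/a_j),
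\]
with $\eta$ decreased as necessary.
\end{proof}

\subsection{Changing the cross-section}

From now on $k\ge3$.

\begin{proposition}\label{p:change}
Let $f,f'\ge0$ be toric functions supported in $P(1)$ with $\int f=\int f'$. There are $C\ge1$ and $\kappa>0$ such that for all $r\ge C$ and $N\ge r^C$,
\[
Nf\re Nf'+Nr^{-k-\kappa}\chi_r
\]
with depth $r^C$ over $P(2r)$.
\end{proposition}

\begin{proof}
Constants may depend on $k$, $f$ and $f'$, but not on the large parameter $\rho$ introduced below.

\step1 {\it The moves.}
By Banyaga's theorem \cite{Ba}, the kernel of the Calabi homomorphism on $\Ham(P(1))$ is its commutator subgroup. So $\ff_{f-f'}$ is a product of $g$ commutators in $\Ham(P(1))$ for some $g$. We take $g\ge39$, so that
\[
c:=\frac{2g-3}{2g+2}\ge\frac{15}{16}.
\]
Apply Proposition \ref{p:handles} to $\Phi=0$, to the function of Corollary \ref{c:machine}, and to $\Phi=f-f'$. For each \emph{shape} $a$ and \emph{direction} $i\in\{1,2,3\}$ we get three \emph{moves} $G_-\re G_+$. Up to the error terms, their costs $(G_+-G_-)/(g+1)$ are at most
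\begin{align*}
\text{type 0:}&\quad u_i^a,\\
\text{type 1:}&\quad u_i^a-2c\,(h_1^a+h_2^a+h_3^a),\\
\text{type 2:}&\quad u_i^a+(f'-f)/(g+1),\quad\text{available if all }a_j\ge1 .
\end{align*}

\step2 {\it Cancelling the costs.}
We have the identity
\begin{equation}\label{e:identity}
\int_0^yu_x\,dx=4y^3\int_y^{2y}h_x\,\frac{dx}{x^3}.
\end{equation}
Indeed, as functions of $p\ge0$ both sides equal $\frac14(2y-p)_+^2-2(y-p)_+^2$, because $h_x/x^3$ is the $x$-derivative of $(x-p)_+^2/(2x^3)$.

For a small $\lambda>0$ put $e(y)=y^{-10/3}\exp(-\lambda|\log y|)$ on $[1/\rho,\rho]$, and $e=0$ elsewhere. Define
\[
v(x)=\frac14\int_x^\infty e(y)\,dy,\qquad
w(x)=x^{-3}\int_{x/2}^xy^3e(y)\,dy .
\]
Integrating \eqref{e:identity} against $e/4$ gives
\begin{equation}\label{e:vw}
\int v(x)\,u_x\,dx=\int w(x)\,h_x\,dx .
\end{equation}
The function $w$ is supported in $[1/\rho,2\rho]$, and
\begin{equation}\label{e:w}
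w(x)\le\tfrac32\,2^\lambda(1-2^{-2/3})\,x^{-7/3}\exp(-\lambda|\log x|).
\end{equation}
For $K>1$ and $1/\rho\le x\le\rho/K$, integration over $[x,Kx]$ yields
\[
v(x)\ge\tfrac3{28}\,K^{-\lambda}(1-K^{-7/3})\,x^{-7/3}\exp(-\lambda|\log x|).
\]
On this range, therefore,
\[
2v\ge\frac{(2K)^{-\lambda}(1-K^{-7/3})}{7\,(1-2^{-2/3})}\;w .
\]
Since $2^{-2/3}>5/8$, we can fix $K$ large and then $\lambda$ small so that
\begin{equation}\label{e:gain}
2v\ge\tfrac8{21}\,w\quad\text{on }(0,\rho/K].
\end{equation}

Put $\mathbf w(a)=w(a_1)w(a_2)w(a_3)\prod_{j\ge4}\one_{[1,2]}(a_j)$. Let $\mathbf v_i$ be the same product with $w(a_i)$ replaced by $2c\,v(a_i)$. By \eqref{e:vw},
\begin{equation}\label{e:cancel}
\int\mathbf v_i\,u_i^a\,da=2c\int\mathbf w\,h_i^a\,da,\qquad i=1,2,3.
\end{equation}
Call $a$ \emph{bad} if $\max(a_1,a_2,a_3)>\rho/K$. For all other shapes, \eqref{e:gain} gives
\begin{equation}\label{e:surplus}
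\mathbf v_1+\mathbf v_2+\mathbf v_3\ge3\cdot\tfrac{15}{16}\cdot\tfrac8{21}\,\mathbf w=\tfrac{15}{14}\,\mathbf w .
\end{equation}
This is the point where three factors are needed.

Let $\mathbf b=\mathbf w$ on bad shapes and $\mathbf b=0$ elsewhere, and let $i(a)$ be the index of the smallest of $a_1,a_2,a_3$. We use moves in direction $i$ with density $\mathbf v_i$, and further moves in direction $i(a)$ with density $\mathbf b$. Assume $\rho\ge2K$. By \eqref{e:surplus} we can assign types to these moves so that type 1 has total density $\mathbf w$, type 2 has total density $\frac1{14}\mathbf w\,\one_{[1,2]^k}$, and the rest has type 0. By \eqref{e:cancel} the total cost is
\begin{equation}\label{e:total}
\gamma\,(f'-f)+\int\mathbf b\,u^a_{i(a)}\,da,
\end{equation}
where $\gamma>0$ does not depend on $\rho$.

The second term is small. We have $u_{i(a)}^a\le2a_{i(a)}\chi_{2a}$ and $a_{i(a)}\le(a_1a_2a_3)^{1/3}$, and by \eqref{e:w}
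\begin{equation}\label{e:bad}
\int\mathbf b\;a_{i(a)}[a]\,da\le C\int_{\text{bad}}\ \prod_{j=1}^3\exp(-\lambda|\log a_j|)\,\frac{da_j}{a_j}\le C\rho^{-\lambda}.
\end{equation}

\step3 {\it Passing to finitely many moves.}
All densities are bounded by $\rho^C$ and supported in $(0,2\rho]^k$. Divide this region into cubes of side $\delta<1/\rho$, where $1/\delta$ is an integer. For each cube, direction and type, let $\mathbf m$ be the integral of the density over the cube. Perform the corresponding move $\lfloor N\mathbf m/((g+1)\gamma)\rfloor$ times, taking as shape the upper corner of the cube. In Proposition \ref{p:handles} take $R=C\rho$, $\eta\le\delta$, and $\mathcal N$ of width $\delta$.

Fix $p$. As functions of $a$, the costs at $p$ are bounded by $C\rho$, and they are uniformly Lipschitz except for jumps at $a_j=p_j$. The cubes which contain such a jump, or for which $p\in\mathcal N$, have total volume at most $\rho^C\delta$. Rounding contributes at most $\rho^C\delta^{-k}$. By \eqref{e:total} and \eqref{e:bad}, the sum of $G_+-G_-$ over all our moves is therefore at most $N(f'-f)+B$, where
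\[
B=\sum_aL_a\chi_{2a}+\rho^C(N\delta+\delta^{-k})\chi_{7\rho},\qquad
\sum_aL_a[a]\le CN\rho^{-\lambda}.
\]
The sums run over the upper corners of the cubes.

Start from $Nf'+B$ and apply the moves one after the other, using (R2). Each move subtracts its $G_+-G_-$, so the final function is at least $Nf$. All intermediate functions are bounded by $\rho^C(N+\delta^{-k})$. Hence $Nf\re Nf'+B$ with a depth of this order.

Let $r$ be a large fixed multiple of $\rho$. Applying Corollary \ref{c:fold} to each term $L_a\chi_{2a}$ gives
\[
Nf\re Nf'+\big(CN\rho^{-\lambda}r^{-k}+\rho^C(N\delta+\delta^{-k})\big)\chi_r .
\]
Take $1/\delta$ to be about a large power of $\rho$, and then $N_0$ a still larger power. For $N_0\le N\le2N_0$ the claim follows with $\kappa=\lambda/2$. A larger $N$ is a sum of numbers in $[N_0,2N_0]$. We treat the summands one at a time by (R2) with $G_0\ge0$, so the depth does not depend on $N$.
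\end{proof}

The error in Proposition \ref{p:change} decays like a power of $r$. It can therefore be summed over infinitely many scales.

\begin{theorem}\label{t:thin}
Let $f\ge0$ be a non-zero toric function supported in $P(1)$, and let $\theta>0$. There are $\rho,R,N_0\ge1$ such that for all $N\ge N_0$ and all $j\ge0$,
\[
Nf\re Nf_j+\theta N\rho^{-k}\chi_\rho
\]
with depth $R$ over $P(2\rho)$. Here $f_j\ge0$ is toric and supported in $P(2^{-j})$, and $2^{-kj}\max f_j<(1+\theta)\int f$.
\end{theorem}

Thus the part of $W(Nf_j)$ in $\{s\ge0\}$ lies in a spike with cross-section $P(2^{-j})$ and volume less than $(1+\theta)N\int f$. The numbers $\rho,R,N_0$ do not depend on $j$.

\begin{proof}
Choose a toric function $f_0\ge0$ supported in $P(1)$ with $\int f_0=\int f$ and $\max f_0<(1+\theta)\int f$. Put $f_j(p)=2^{kj}f_0(2^jp)$. Let $C$ and $\kappa$ be constants of Proposition \ref{p:change} for both pairs $(f,f_0)$ and $(f_0,f_1)$. Let $r$ be large and $N\ge N_0=r^{C+n+1}$. The first pair gives $Nf\re Nf_0+Nr^{-k-\kappa}\chi_r$.

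Apply the proposition to the second pair with $r_j=2^{j/(2C)}r$ and $2^{nj}N$ in place of $r$ and $N$, and rescale by (R3) with $\sigma=2^{-j}$. We get
\[
Nf_j\re Nf_{j+1}+Nr_j^{-\kappa}\,a_j^{-k}\chi_{a_j},\qquad a_j=2^{-j}r_j\le2^{-j/2}r,
\]
with depth $2^{-j}r_j^C\le r^C$. Let $\rho$ be a large fixed multiple of $r$. By Corollary \ref{c:fold}, the last term can be replaced by $C'(Nr_j^{-\kappa}\rho^{-k}+2^{-j/4}\rho)\chi_\rho$, and the error of the first pair is treated in the same way. The sum of all these coefficients is at most $C''(Nr^{-\kappa}\rho^{-k}+\rho)$. For large $r$ this is less than $\theta N\rho^{-k}$. Now compose the relations, using (R2) with $G_0\ge0$.
\end{proof}

\section{Packings}

\subsection{Filling by spikes}

\begin{lemma}\label{l:fill}
Let $M$ be connected and let $Z\subset M$ be compact and contractible. Suppose that finitely many disjoint segments in $\partial Z$ are given, each of the form $\{0\}\times J_\nu\times\{0\}$ in a Darboux chart $(s,t,z)$ in which $Z=\{s\le0\}$. Let $\sum v_\nu<\Vol(M\setminus Z)$. Then for all small $\tau$, any spikes with ports $J_\nu$, cross-section $P(\tau)$ and volumes at most $v_\nu$ embed disjointly in $M$. The embeddings are the inclusion near the ports and otherwise avoid $Z$.
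\end{lemma}

\begin{proof}
By duality, $H_1(M,M\setminus Z;\ZZ/2)\cong\check H^{2n-1}(Z;\ZZ/2)=0$, so $M\setminus Z$ is connected. Choose finitely many disjoint closed Darboux boxes $U\times Q(b)$ in $M\setminus Z$, and distribute them so that the boxes assigned to $\nu$ have total volume larger than $v_\nu$. Join the centre of the lower face of each box to a point of its $J_\nu$, by disjoint arcs which otherwise avoid $Z$ and the boxes.

By Moser's argument, the charts at the two ends of an arc extend to a symplectic product chart along it; compare the proof of Theorem 3 in \cite{S1}. For small $\tau$ each such chart contains the product of a narrow strip with $\ov{P(\tau)}$. Continue each strip by a spike which Lemma \ref{l:fold} folds into the box. As $\tau\to0$, these spikes fill the boxes arbitrarily well. A thin collar of $J_\nu$, its strips and the bases of these spikes form a disc of area larger than $v_\nu/\tau^k$. The base of the given spike embeds in this disc relative to the port.
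\end{proof}

\subsection{Full packings}

Theorem \ref{t:thin} wastes a fraction $\theta$ of the volume, and $\theta$ has to be fixed before $\ee$. To recover this volume, we first split off a small part of the domain without loss and embed it last.

\begin{proof}[Proof of Theorem 2]
After rescaling $\omega$ by a factor depending only on $n$ and $w(M)$, we may assume that a Darboux chart of $M$ contains $[-2,2]\times[0,1]\times\ov{P(2)}$. We may also assume that $\Delta\subset[0,1)^k$. Put $V=\Vol(M)\ge1$ and $X=X_f(\ee,L)$. Increasing $L$, we arrange that $\Vol(X)\ge V/2$. Write $V-\Vol(X)=5\eta$. The constants $c,C>0$ depend only on $f$.

\step1 {\it Splitting the domain.}
Fix a toric function $\varpi$, supported in the interior of $\Delta$, with $0\le\varpi\le f$ and equal to a positive constant on some open set $O\subset\CC^k$. Fix small numbers $\theta_0\ll\mu_0\ll1$, depending only on $f$, and put $\mu=\mu_0/V$ and $\theta=\theta_0/V$. Fix a toric function $\tilde f\ge0$ supported in $P(1)$ with
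\[
\tilde f>f-\mu\varpi\ \text{ on }\Delta,\qquad
\int\tilde f\le\int(f-\mu\varpi)+\theta\int f .
\]
Let $\rho,R,N_0$ be given by Theorem \ref{t:thin} for $\tilde f$ and $\theta$. None of these choices depends on $\ee$ or $\eta$.

Put $G_2=\mu L\varpi(p/\ee)$, so that $c\mu_0\le\int G_2\le\mu_0$. Choose a toric function $G_1$ with $0\le G_1\le L\tilde f(p/\ee)$ such that
\[
G_1+G_2>Lf(p/\ee)\ \text{ on }\ee\Delta,\qquad\int(G_1+G_2)<\Vol(X)+\eta .
\]
Choose $0<\delta\le\theta_0$ with $\delta\ee^k\le\eta$. By the Loop Lemma in the $z_0$-plane, $X$ embeds in the part of $W(G_1+G_2)$ with $s>-\delta$, $0<t<1$ and $z\in P(\ee)$.

Let $h$ be the value of $G_2$ on $\sqrt\ee\,O$. For small $\tau$ consider the cubes of a grid of side $2\sqrt\tau$ which lie in $\sqrt\ee\,O$. Let $z_i$ be their centres, and put $b_i(z)=h\chi_{\tau/2}(z-z_i)$. Then
\begin{equation}\label{e:v}
v:=\sum_i\int b_i\ge c\mu_0 ,
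\end{equation}
with $c$ independent of $\tau$. The functions $b_i$ and $G_2-\sum b_i$ are non-negative and Poisson commute. Applying (R1) twice gives
\[
G_1+G_2\re H_1+H_2+H_3\quad\text{with depth }0 .
\]
Here $H_1$ is $G_1$ placed in the first third of the time interval, and $H_2$ is $G_2-\sum b_i$ placed in the second third. The Hamiltonian $H_3$ consists of the $b_i$, placed in the last third with time profiles that we are free to choose.

\step2 {\it Thinning the bumps.}
Let $\theta'>0$, and let $\rho',R',N_0'$ be given by Theorem \ref{t:thin} for $\chi_{1/2}$ and $\theta'$. For small $\tau$ we have $h/\tau\ge N_0'$. By (R3), the theorem applies to each $b_i$, with depth $\tau R'$ over the translate of $P(2\rho'\tau)$ centred at $z_i$. Its error term has height $\theta'h\rho'^{-k}$.

Colour the bumps with at most $C\rho'^k$ colours so that these translates are disjoint for bumps of the same colour. Give each colour its own time interval, all of equal length, and apply the theorem to all bumps. Compressing time multiplies heights and depths by $C\rho'^k$. So over the last third, $W(H_3)$ embeds in the union of $\{s<h_3\}$, where $h_3=C\theta'h$, and of disjoint spikes standing on $\{s=h_3\}$. The spikes have total volume at most $(1+\theta')v$. Their cross-section can be made arbitrarily small without changing anything else.

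Choose $\theta'$ so small that $h_3\le1$, $h_3\ee^k\le\eta$ and $\theta'V\le\eta$. Then choose $\tau$ so small that the depth is less than $\delta$ and all translates lie in $P(\ee)$. Since $X$ is compact, for some $0<\delta'<\delta$ it now embeds in the union of these spikes and the compact contractible set
\[
Y=\{-\delta\le s\le H_1+H_2-\delta'\}\ \cup\ \{-\delta\le s\le h_3,\ t\ge\tfrac23\}
\]
in $\RR\times[0,1]\times\ov{P(\ee)}$. We call the second set the \emph{slab}. We have
\begin{equation}\label{e:Y}
\Vol(Y)\le\int G_1+\int G_2-v+2\eta\le V-v-2\eta .
\end{equation}

\step3 {\it Embedding $Y$.}
We embed $Y$ in $M$ by a map which is the inclusion near the slab. Over the second third we use $G_2-\sum b_i\le(\max G_2)\chi_\ee$ and Corollary \ref{c:fold}. It folds this part of $Y$ into our chart, below the height $C(\mu_0+\sqrt\ee)\le1$.

Over the first third we use $G_1\le L\tilde f(p/\ee)$. For small $\ee$ we have $L/\ee\ge V/(2\ee^n\int f)\ge N_0$. So Theorem \ref{t:thin} applies, after rescaling by (R3). Its error term is $\theta L\rho^{-k}\chi_{\rho\ee}$, which we fold by Corollary \ref{c:fold}. The first third of $Y$ thus embeds in the union of the box
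\[
[-h_1,h_1]\times[0,\tfrac13]\times\ov{P(2)},\qquad h_1=C(\theta_0+\sqrt{\rho\ee}+\ee R),
\]
and one spike standing on it. This spike has arbitrarily small cross-section, and its volume is at most
\[
(1+\theta)L\ee^k\int\tilde f\le\int G_1+3\theta_0 .
\]

Let $Z$ be the union of the box and the image of the part of $Y$ with $t\ge\frac13$. It is compact and contractible. The volumes of $Z$ and of the spike add up to at most
\[
\int G_1+\int G_2-v+2\eta+C(\theta_0+\sqrt{\rho\ee}+\ee R).
\]
By \eqref{e:v} the last term is less than $v$, provided that $\theta_0$ is small compared to $\mu_0$ and $\ee\le\ee_0$. Here $\ee_0$ depends only on $f$ and $V$. The total is then less than $V$, and Lemma \ref{l:fill} embeds the spike in the complement of $Z$. This embeds $Y$.

\step4 {\it Filling the rest.}
The image of $Y$ is compact and contractible. By \eqref{e:Y} its complement has volume at least $v+2\eta$, while the spikes of Step 2 have total volume at most $v+\eta$. We now choose their cross-section so small that Lemma \ref{l:fill} applies, and attach them to the top of the slab. This embeds $X$ in $M$.
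\end{proof}

\begin{proof}[Proof of Theorem 1]
Scale $\omega$ so that $w(M)=1$. If a multiple $E(\ee,\dots,\ee,a\ee)$ or $P(\ee,\dots,\ee,a\ee)$ has volume less than $\Vol(M)$, then $\ee^n<n!\Vol(M)/a$. For $a\ge n!\Vol(M)/\ee_0^n$, Theorem 2 embeds all such multiples.
\end{proof}

\begin{proof}[Proof of Corollary 3]
(i) Buse and Hind \cite[Theorem 1.1]{BH} proved that for every ellipsoid $E_0$ there is a number $S$ with the following property: if $a_n/a_1>S$ and $E=E(a_1,\dots,a_n)$ has the same volume as $E_0$, then $\lambda E$ embeds in $E_0$ for all $\lambda<1$. Take for $E_0$ the multiple of $E(1,\dots,1,a_0)$ of volume $\Vol(M)$. By Theorem 1, $\lambda E_0$ embeds in $M$ for all $\lambda<1$, and the claim follows.

(ii) Divide the $z_0$-plane into $N$ equal sectors. By the Loop Lemma, $N$ disjoint copies of $X_f(\ee,\ee)$ embed in any neighbourhood of $X_f(\ee,N\ee)$. Now apply Theorem 2.
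\end{proof}

\subsection{Dimension six}\label{s:six}

Our construction needs $k\ge3$ only for the surplus \eqref{e:surplus}. For $k=2$ no choice of weights can produce a surplus. To see this, fix $\tau>0$ and put
\[
\nu_\tau(G)=\int_{\{p_1,p_2\ge\tau\}}G\,dp .
\]
A direct computation gives
\[
\int_\tau^\infty h_y=\frac{\tau\,(y-\tau)_+^2}{2y}\le\frac\tau2\,(y-\tau)_+,\qquad
\int_\tau^\infty u_y\ge2\tau\,(y-\tau)_+ .
\]
Hence $\nu_\tau\big(u_i^a-2(h_1^a+h_2^a)\big)\ge0$ for all $a$ and $i$, and the two terms agree to first order as $\tau\to0$. The moves of type 1 therefore never return more than they cost, as measured by $\nu_\tau$. On the other hand, $\nu_\tau$ vanishes on spikes that are thinner than $\tau$. We do not know whether $\nu_\tau$ reflects an actual embedding obstruction in dimension six.

\begin{thebibliography}{CHLS}

\bibitem[Ba]{Ba} A.~Banyaga, Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique, \emph{Comment. Math. Helv.} 53 (1978), 174--227.

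\bibitem[B1]{B1} P.~Biran, A stability property of symplectic packing, \emph{Invent. Math.} 136 (1999), 123--155.

\bibitem[B2]{B2} P.~Biran, Lagrangian barriers and symplectic embeddings, \emph{Geom. Funct. Anal.} 11 (2001), 407--464.

\bibitem[BH]{BH} O.~Buse and R.~Hind, Ellipsoid embeddings and symplectic packing stability, \emph{Compos. Math.} 149 (2013), 889--902.

\bibitem[BHO]{BHO} O.~Buse, R.~Hind and E.~Opshtein, Packing stability for symplectic 4-manifolds, \emph{Trans. Amer. Math. Soc.} 368 (2016), 8209--8222.

\bibitem[CHLS]{CHLS} K.~Cieliebak, H.~Hofer, J.~Latschev and F.~Schlenk, Quantitative symplectic geometry, in \emph{Dynamics, ergodic theory, and geometry}, MSRI Publ. 54 (2007), 1--44.

\bibitem[CH]{CH} D.~Cristofaro-Gardiner and R.~Hind, Boundaries of open symplectic manifolds and the failure of packing stability, arXiv:2307.01140.

\bibitem[E]{E} O.~Edtmair, Packing stability and the subleading asymptotics of symplectic Weyl laws, arXiv:2509.15390.

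\bibitem[Gr]{Gr} M.~Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985), 307--347.

\bibitem[Gu]{Gu} L.~Guth, Symplectic embeddings of polydisks, \emph{Invent. Math.} 172 (2008), 477--489.

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{Introduction to Symplectic Topology}, 3rd ed., Oxford University Press, 2017.

\bibitem[O]{O} OpenAI, Symplectic ball packings in higher dimensions, preprint, September 2026, github.com/openai/math.

\bibitem[S1]{S1} F.~Schlenk, On symplectic folding, arXiv:math/9903086.

\bibitem[S2]{S2} F.~Schlenk, Symplectic embedding problems, old and new, \emph{Bull. Amer. Math. Soc.} 55 (2018), 139--182.

\bibitem[Sm]{Sm} S.~Smale, Diffeomorphisms of the 2-sphere, \emph{Proc. Amer. Math. Soc.} 10 (1959), 621--626.

\bibitem[W]{W} J.~Wood, Bundles with totally disconnected structure group, \emph{Comment. Math. Helv.} 46 (1971), 257--273.

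\end{thebibliography}

\end{document}
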